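\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\DD}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sign}{\operatorname{sign}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\ol}{\overline}
\newcommand{\av}[1]{\langle #1\rangle}

\title[Left invertibility and interpolation]{Left invertible Toeplitz operators on $H^p$ and interpolation in Paley-Wiener and backward shift invariant spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

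\begin{document}

\begin{abstract}
We describe the interpolating sequences of the Paley-Wiener spaces $PW^p_\pi$ for all $1<p<\infty$. They are the sequences that satisfy the Carleson condition and lie in the zero set of an entire function of type at most $\pi$ obeying a Muckenhoupt condition. The description comes from a factorization theorem: a Toeplitz operator on $H^p$ is bounded below if and only if its symbol is an inner function times the symbol of an invertible Toeplitz operator. For $p=2$ this is a classical consequence of Nehari's theorem. For $p\ne2$ we apply Nehari's theorem with a weight selected by a fixed point argument. We also obtain criteria for interpolation and sampling in backward shift invariant spaces, and the existence of bounded linear interpolation operators.
\end{abstract}

\maketitle

\section{Introduction}

By the theorems of Carleson \cite{Ca} and of Shapiro and Shields \cite{SS}, all Hardy spaces have the same interpolating sequences. Let $1<p<\infty$ and let $S$ be a sequence of distinct points of the unit disk $\DD$. Every family $(v_a)_{a\in S}$ with
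\begin{equation}\label{data}
 \sum_{a\in S}(1-|a|)|v_a|^p<\infty
\end{equation}
is the restriction of a function in $H^p$ if and only if
\[
 \inf_{a\in S}\prod_{a'\in S\setminus\{a\}}\Big|\frac{a-a'}{1-\ol{a}a'}\Big|>0 ,
\]
a condition we denote by $S\in(C)$.

In the backward shift invariant space $K^p_I=H^p\cap I\ol{zH^p}$ attached to an inner function $I$, the answer depends on $p$ and is much harder to find. Amar and Hartmann \cite{AH} showed, under additional hypotheses on $I$, $S$ and $p$, that uniform minimality of the reproducing kernels gives interpolation once the space is enlarged. They also pointed to two missing tools. For general $p$ the interpolating sequences had not been described even for the Paley-Wiener spaces, and there was no usable criterion for left invertibility of the Toeplitz operator that governs the problem. This paper supplies both.

Let $PW^p_\pi$ be the space of entire functions of exponential type at most $\pi$ that belong to $L^p(\R)$. A sequence $\Lambda$ of distinct complex numbers is \emph{interpolating} for $PW^p_\pi$ if every family $(v_\lambda)$ with
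\begin{equation}\label{dataPW}
 \sum_{\lambda\in\Lambda}|v_\lambda|^pe^{-p\pi|\Im\lambda|}(1+|\Im\lambda|)<\infty
\end{equation}
is the restriction of a function in $PW^p_\pi$. It is \emph{complete interpolating} if that function is unique. The Carleson condition now reads
\begin{equation}\label{CPW}
 \sup_{\lambda\in\Lambda}\sum_{\mu\in\Lambda\setminus\{\lambda\}}
 \frac{(1+|\Im\lambda|)(1+|\Im\mu|)}{|\lambda-\mu|^2}<\infty ,
\end{equation}
which for real sequences means uniform separation.

\begin{theorem}\label{thmPW}
Let $1<p<\infty$. A sequence $\Lambda\subset\C$ is interpolating for $PW^p_\pi$ if and only if it satisfies \eqref{CPW} and there is an entire function $G$ of exponential type at most $\pi$, vanishing on $\Lambda$, such that
\begin{equation}\label{ApG}
 \Big(\frac{|G(x)|}{\min(1,\dist(x,\Lambda))}\Big)^p
\end{equation}
is a Muckenhoupt $(A_p)$ weight on $\R$. In that case there is a bounded linear interpolation operator.
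\end{theorem}

Complete interpolating sequences were described by Pavlov, Nikolski and Minkin for $p=2$ (see \cite{HNP,Mi}) and by Lyubarskii and Seip \cite{LS} for all $p$. In their criterion $G$ is the generating function of $\Lambda$, so it has no other zeros. Theorem \ref{thmPW} says that without uniqueness one simply allows $G$ further zeros and smaller type. The difficult part is to produce $G$.

We obtain it from a theorem on Toeplitz operators $T_\vp f=P_+(\vp f)$, where $P_+$ is the Riesz projection. Recall that $T_\vp$ is \emph{bounded below} on $H^p$ if $\|T_\vp f\|_p\ge c\|f\|_p$ for some $c>0$.

\begin{theorem}\label{thmT}
Let $1<p<\infty$ and $\vp\in L^\infty(\T)$. The following assertions are equivalent.
\begin{enumerate}
\item $T_\vp$ is bounded below on $H^p$.
\item $T_\vp$ has a bounded left inverse on $H^p$.
\item $\vp=J\vp_0$, where $J$ is inner and $T_{\vp_0}$ is invertible on $H^p$.
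\end{enumerate}
If $|\vp|=1$ a.e., they are also equivalent to
\begin{enumerate}
\item[(4)] $\vp=J\,\ol h/h$, where $J$ is inner, $h$ is outer and $|h|^p\in(A_p)$.
\end{enumerate}
\end{theorem}

The same theorem applies to an arbitrary inner function $I$, provided that $\sup_{a\in S}|I(a)|<1$. The kernels $k^I_a(z)=(1-\ol{I(a)}I(z))/(1-\ol az)$, $a\in S$, then have norms comparable to those of the Cauchy kernels, so that \eqref{data} is the natural space of data. We call $S$ \emph{interpolating} for $K^p_I$ if all such data are attained in $K^p_I$, and \emph{complete interpolating} if they are attained uniquely. We call it \emph{sampling} if $\|f\|_p^p\simeq\sum_{a\in S}(1-|a|)|f(a)|^p$ on $K^p_I$.

\begin{theorem}\label{thmK}
Let $1<p<\infty$, let $I$ be inner, and suppose that $\sup_{a\in S}|I(a)|<1$.
\begin{enumerate}
\item $S$ is interpolating for $K^p_I$ if and only if $S\in(C)$ and some $G\in K^p_{zI}$ vanishes on $S$ and satisfies $|G|^p\in(A_p)$. In that case there is a bounded linear interpolation operator.
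\item A sequence $S\in(C)$ is sampling for $K^p_I$ if and only if it is complete interpolating for $K^p_{IJ}$ for some inner function $J$.
\end{enumerate}
\end{theorem}

In this setting, interpolation in $K^p_I$ is equivalent to unconditionality of $(k^I_a)_{a\in S}$ in $K^{p'}_I$, $1/p+1/p'=1$ (see \cite[Section 2.2]{AH} and \cite[Part II, Theorem 6.3]{HNP}). So (1) also describes the unconditional sequences of such kernels.

For $p=2$ these criteria belong to the Hilbert space theory. There (1) and (2) of Theorem \ref{thmT} are trivially equivalent, and for unimodular $\vp$ they mean $\dist(\vp,H^\infty)<1$, by Nehari's theorem. This is the basis of the Devinatz-Widom theorem and of the work of Hru\v{s}\v{c}ev, Nikolski and Pavlov \cite{HNP}; see also \cite{Ni,HSS,Bo}. Ortega-Cerd\`a and Seip \cite{OS} described the sampling sequences of $PW^2_\pi$ by means of de Branges spaces. For $p\neq2$, Rochberg \cite{Ro} characterized the invertible Toeplitz operators, and Schuster and Seip \cite{SchS} gave sufficient conditions for interpolation. To our knowledge, neither (1)$\Rightarrow$(3) nor (1)$\Rightarrow$(2) of Theorem \ref{thmT} was known for $p\ne2$.

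Here is the idea of the proof. A lower bound in $L^p$ implies lower bounds in $L^2(b)$ for a large family of weights $b$. This principle is due to Maurey and Rubio de Francia (see \cite[Chapter VI]{GR}), and Cotlar and Sadosky \cite{CS} combined it with a lifting theorem to get $L^p$ versions of the Helson-Szeg\H{o} theorem. For each such $b$, Nehari's theorem gives a factorization $\vp=J\ol h/h$. However, $J$ and $h$ depend on $b$, and we only learn that $|h|^2b\in(A_2)$. The factorizations cannot be averaged, because inner functions do not form a convex set. Instead we use Brouwer's theorem to find a weight $b$ that detects, at every scale, a possible failure of $(A_p)$ for the very function $h$ that it produces. Fixed point theorems have been used before to construct weights, notably by Rutsky \cite{Ru} in the theory of BMO-regular lattices.

Section \ref{S2} collects facts about weights and translates interpolation and sampling into properties of Toeplitz operators. Section \ref{S3} derives the results on Paley-Wiener spaces from Theorem \ref{thmT}. Section \ref{S4}, which does not depend on Section \ref{S3}, proves Theorems \ref{thmT} and \ref{thmK}.

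\section{Preliminaries}\label{S2}

\subsection{Weights}

Integrals on $\T$ refer to normalized Lebesgue measure. For an arc $Q$ we write $\av f_Q$ for the mean of $f$ over $Q$, and $\|f\|_*=\sup_Q\av{|f-\av f_Q|}_Q$ for the BMO norm. If $w>0$ and $\log w\in L^1$, put
\[
 \gamma_Q(w)=\exp\av{\log w}_Q,\qquad A_Q(w)=\frac{\av w_Q}{\gamma_Q(w)}\ge1 .
\]
The condition $|h|^p\in(A_p)$ means that
\begin{equation}\label{Ap}
 \av{|h|^p}_Q\,\av{|h|^{-p'}}_Q^{p-1}=A_Q(|h|^p)\,A_Q(|h|^{-p'})^{p-1}
\end{equation}
is bounded over all arcs. It is equivalent to $|h|^{-p'}\in(A_{p'})$. On $\R$ one uses intervals instead of arcs, and an $(A_p)$ weight $w$ satisfies $\int w(x)(1+|x|)^{-p}dx<\infty$.

We use the following standard facts, for which see \cite[Chapters IV and VI]{Ga}. The projection $P_+$ is bounded on $L^p(w)$ exactly when $w\in(A_p)$, on the circle and on the line. The conjugate function satisfies $\|\tilde v\|_*\lesssim\|v\|_\infty$. Finally, by the easy half of the Helson-Szeg\H{o} theorem, for real $v$,
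\begin{equation}\label{HS}
 \|v\|_\infty\le\alpha<\pi/2\quad\Longrightarrow\quad\sup_QA_Q(e^{\pm\tilde v})\le C(\alpha).
\end{equation}

\subsection{Toeplitz operators and interpolation}

This subsection applies both to the disk and to the upper half-plane $\C_+$. Put $P_-=\mathrm{Id}-P_+$ and $H^p_-=P_-L^p$, so that $K^p_I=H^p\cap IH^p_-$. The adjoint of $T_\vp$ on $H^p$ is $T_{\ol\vp}$ on $H^{p'}$. Since $P_+$ is bounded, $T_\vp$ is bounded below if and only if there is $M\ge1$ with
\begin{equation}\label{LB}
 \|f\|_p\le M\|\vp f+g\|_p,\qquad f\in H^p,\ g\in H^p_- .
\end{equation}
If $h$ is outer and $|h|^p\in(A_p)$, then $T_{\ol h/h}$ is invertible on $H^p$, with inverse $f\mapsto hP_+(f/\ol h)$ (see \cite{Ro,BS}). For inner $J$ we have $T_{J\vp_0}=T_{\vp_0}T_J$ and $T_{\ol J}T_J=\mathrm{Id}$. This gives the implications (4)$\Rightarrow$(3)$\Rightarrow$(2)$\Rightarrow$(1) of Theorem \ref{thmT}, in both settings.

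The next lemma is a version of the reduction in \cite{HNP}, with a second inner function to account for points in the lower half-plane, as in \cite{Mi}.

\begin{lemma}\label{lemR}
Let $I,B_1,B_2$ be inner, let $\psi=\ol IB_1B_2$, and define
\[
 \mathcal R:K^p_I\to (H^p/B_1H^p)\times(H^p_-/\ol{B_2}H^p_-),\qquad
 \mathcal RF=([F],[\ol IF]).
\]
Then $\mathcal R$ is onto if and only if $T_\psi$ is onto, and $\mathcal R$ is bounded below if and only if $T_\psi$ is. If $T_\psi$ has a bounded linear right inverse, so does $\mathcal R$.
\end{lemma}

\begin{proof}
Let $F_+\in H^p$ and $F_-\in H^p_-$. A preimage of $([F_+],[F_-])$ is the same thing as a function $F=F_+-B_1f$, $f\in H^p$, with $\ol IF-F_-\in\ol{B_2}H^p_-$. This condition says that
\[
 T_\psi f=P_+\big(\ol IB_2(F_+-IF_-)\big).
\]
Since $H^p+IH^p_-=L^p$, the right hand side runs over all of $H^p$. This proves the first assertion. It also proves the last one, because $B_1P_-\ol{B_1}F_+$ and $\ol{B_2}P_+B_2F_-$ are representatives that depend linearly and boundedly on the two classes.

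Suppose that \eqref{LB} holds for $\psi$. Given $F\in K^p_I$, write $F=B_1f+e_1=-I\ol{B_2}g+e_2$ with $f\in H^p$, $g\in H^p_-$ and $\|e_1\|_p+\|e_2\|_p\lesssim\|\mathcal RF\|$. Then $|\psi f+g|=|e_2-e_1|$, so $\|F\|_p\le\|f\|_p+\|e_1\|_p\lesssim\|\mathcal RF\|$.

Conversely, let $\mathcal R$ be bounded below. Given $f$ and $g$, put $e=B_1f+I\ol{B_2}g$. The function $F=B_1f-P_+e=P_-e-I\ol{B_2}g$ belongs to $K^p_I$, and $\|\mathcal RF\|\lesssim\|e\|_p$. Hence $\|f\|_p\le\|F\|_p+\|P_+e\|_p\lesssim\|e\|_p=\|\psi f+g\|_p$.
\end{proof}

If $B_1$ is the Blaschke product of a Carleson sequence, restriction to that sequence identifies $H^p/B_1H^p$ with the weighted $l^p$ space of data \cite{SS}. The same holds for the second factor.

\subsection{Passing to the half-plane}

For $p\ne2$ the usual isometry between Hardy spaces does not commute with $P_+$, so we give the transfer explicitly.

\begin{lemma}\label{lemH}
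If the implication {\rm(1)$\Rightarrow$(4)} of Theorem \ref{thmT} holds for unimodular symbols on $\T$, then it holds for unimodular symbols on $\R$.
\end{lemma}

\begin{proof}
Let $c(x)=(x-i)/(x+i)$, $Uf=(f\circ c)/(x+i)$ and $\omega(z)=(z+i)^{1-2/p}$. The map $U$ intertwines the two Riesz projections, and it is a multiple of an isometry from $L^p(\T,w)$ onto $L^p(\R,|\omega|^p\,w\circ c)$. Therefore $w\in(A_p)$ on $\T$ implies $|\omega|^p\,w\circ c\in(A_p)$ on $\R$.

Moreover, $\omega U$ maps $H^p$ of the disk onto $H^p$ of $\C_+$, and $\ol\omega U$ does the same for $H^p_-$. Define $\vp_1$ on $\T$ by $\vp_1\circ c=\vp\,\omega/\ol\omega$. Since $\vp\,\omega Uf+\ol\omega Ug=\ol\omega U(\vp_1f+g)$, inequality \eqref{LB} passes from $\vp$ to $\vp_1$. If $\vp_1=J\ol{h_1}/h_1$ as in (4), then $J\circ c$ and $h=\omega\,(h_1\circ c)$ give the required factorization of $\vp$.
\end{proof}

\section{Paley-Wiener spaces}\label{S3}

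In this section we take Theorem \ref{thmT} for granted. Let $\Theta(z)=e^{2\pi iz}$. Multiplication by $e^{i\pi z}$ maps $PW^p_\pi$ onto the space $K^p_\Theta$ of the upper half-plane, and vertical translations are automorphisms of $PW^p_\pi$ (see \cite[Section 3]{AH}).

Carleson's theorem shows that every interpolating sequence satisfies \eqref{CPW}. In turn, \eqref{CPW} implies the Carleson condition in all upper and lower half-planes, and the boundedness of the restriction map from $PW^p_\pi$ to the space \eqref{dataPW}. These facts are in \cite[Section 2]{LS}, where their proofs make no use of completeness.

\begin{proof}[Proof of Theorem \ref{thmPW}]
We may assume that $\Lambda$ is nonempty and satisfies \eqref{CPW}.

\emph{Case 1: $\inf_\Lambda|\Im\lambda|>0$.} The weight \eqref{ApG} is then comparable to $|G|^p$. Let $B_1$ and $B_2$ be the Blaschke products of $\C_+$ with zero sets $\Lambda\cap\C_+$ and $\ol\Lambda\cap\C_+$. By Lemma \ref{lemR}, $\Lambda$ is interpolating if and only if $T_{\ol\Theta B_1B_2}$ maps $H^p$ onto itself, that is, if and only if $T_{\Theta\ol{B_1B_2}}$ is bounded below on $H^{p'}$. Apply Theorem \ref{thmT} and Lemma \ref{lemH} with exponent $p'$, and put $W=1/h$. The condition becomes
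\begin{equation}\label{fact}
 \Theta\ol{B_1B_2}=JW/\ol W,\qquad J\text{ inner},\quad W\text{ outer},\quad|W|^p\in(A_p).
\end{equation}
When it holds, $T_{\ol\Theta B_1B_2}$ is right invertible, so there is a bounded linear interpolation operator.

Assume \eqref{fact} and define on $\R$
\[
 G=e^{-i\pi x}B_1JW=e^{i\pi x}\ol{B_2W}.
\]
Fix $\lambda_0\in\Lambda$. As $W/(z+i)\in H^p$, the two expressions show that $e^{i\pi x}G/(x-\lambda_0)$ lies in $H^p\cap\Theta H^p_-$. Thus $G$ extends to an entire function of type at most $\pi$. The first expression shows that $G$ vanishes on $\Lambda\cap\C_+$, and the second that it vanishes on the rest of $\Lambda$. Finally $|G|=|W|$ on $\R$.

Conversely, let $G$ be as in the theorem. Then $G/(z-\lambda_0)\in PW^p_\pi$, so there are factorizations
\[
 e^{i\pi z}G(z)=B_1J_1W,\qquad e^{i\pi z}\ol{G(\ol z)}=B_2J_2W
\]
in $\C_+$, where $J_1,J_2$ are inner and $W$ is outer with $|W|=|G|$ on $\R$. Comparing boundary values gives \eqref{fact} with $J=J_1J_2$.

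\emph{Case 2: general $\Lambda$.} We reflect the points close to $\R$. Choose $0<\eps<1$ so that distinct points of $\Lambda$ are at least $20\eps$ apart, and put
\[
 \Lambda_0=\{\lambda\in\Lambda:|\Im\lambda|<\eps\},\qquad
 \Lambda_1=\Lambda\setminus\Lambda_0,\qquad\lambda^*=\ol\lambda+4i\eps .
\]
We may suppose that $\Lambda_0$ is nonempty. Since $|\lambda-\lambda^*|<6\eps$ on $\Lambda_0$, the sequence $\Lambda'=\Lambda_0^*\cup\Lambda_1$ satisfies \eqref{CPW}, and it falls under Case 1.

Let $\beta$ be the Blaschke product of the half-plane $\Im z<2\eps$ with zeros $\Lambda_0$. It is meromorphic in $\C$, with poles $\Lambda_0^*$. When $|z-\lambda|\ge12\eps$, the factor corresponding to $\lambda$ satisfies
\[
 \Big|\log\Big|\frac{z-\lambda}{z-\lambda^*}\Big|\Big|\lesssim\frac{|\Im z-2\eps|}{|z-\lambda|^2}.
\]
The sum of these terms is bounded in $z$, because $\Lambda_0$ is separated and lies in a strip. Hence
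\begin{equation}\label{beta}
 |\beta(z)|\simeq\frac{\min(1,\dist(z,\Lambda_0))}{\min(1,\dist(z,\Lambda_0^*))},\qquad z\in\C .
\end{equation}
By the maximum principle on small disks, multiplication by $\beta$ is a bijection from the entire functions of type at most $\pi$ vanishing on $\Lambda_0^*$ onto those vanishing on $\Lambda_0$. It preserves the $L^p$ norm on the line $\Im z=2\eps$, and $|\beta|\simeq1$ on $\Lambda_1$.

Now $\Lambda$ is interpolating if and only if $\Lambda_0$ is interpolating and the functions of $PW^p_\pi$ that vanish on $\Lambda_0$ attain all admissible data on $\Lambda_1$. The first property is unchanged when $\Lambda_0$ is replaced by $\Lambda_0^*$, in view of the map $f(z)\mapsto\ol{f(\ol z+4i\eps)}$. So is the second, in view of multiplication by $\beta$. Thus $\Lambda$ is interpolating if and only if $\Lambda'$ is. The same two maps turn a linear interpolation operator for $\Lambda'$ into one for $\Lambda$: first interpolate on $\Lambda_0$, then correct the values on $\Lambda_1$.

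Finally, if $G=\beta G_1$, then \eqref{beta} shows that the weight \eqref{ApG} is comparable to $|G_1|^p$. So the condition of the theorem holds for $\Lambda$ exactly when it holds for $\Lambda'$.
\end{proof}

\begin{remark}
Nothing is required of the separation of the additional zeros of $G$, so the theorem does not place $\Lambda$ inside a complete interpolating sequence. Indeed, Seip \cite{Se} found real interpolating sequences for $PW^2_\pi$ that have no such completion by real points.
\end{remark}

\begin{remark}
The function $G$ may have to change with $p$. Let $\Gamma$ consist of $0$ and the points $k+\sign(k)/4$, $k\in\mathbb Z\setminus\{0\}$. It is not interpolating for $p=2$, and its generating function satisfies $|G(x)|\simeq\dist(x,\Gamma)(1+|x|)^{-1/2}$ (see \cite[Section 3]{AH}). This $G$ meets the condition of Theorem \ref{thmPW} for $p<2$, and $(z+i)G$ meets it for $p>2$. So $\Gamma$ is interpolating exactly when $p\ne2$. The case $p<2$, asked about in \cite{AH}, can also be read off from \cite{LS}.
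\end{remark}

A real sequence $\Lambda$ is \emph{sampling} for $PW^p_\pi$ if $\|f\|_p^p\simeq\sum_\Lambda|f(\lambda)|^p$ on that space. The following is the counterpart for all $p$ of the theorem of Ortega-Cerd\`a and Seip \cite{OS}.

\begin{corollary}
Let $1<p<\infty$, let $\Lambda\subset\R$ be uniformly separated, and let $B$ be the Blaschke product with zeros $\Lambda+i$. The following assertions are equivalent.
\begin{enumerate}
\item $\Lambda$ is sampling for $PW^p_\pi$.
\item $\ol\Theta B=J\ol h/h$ with $J$ inner, $h$ outer and $|h|^p\in(A_p)$.
\item For some inner function $J$, restriction to $\Lambda+i$ is an isomorphism from $K^p_{\Theta J}$ onto $l^p$.
\end{enumerate}
\end{corollary}

\begin{proof}
Translate by $i$ and apply Lemma \ref{lemR} with $B_1=B$ and $B_2=1$. Then (1) says that $T_{\ol\Theta B}$ is bounded below on $H^p$, and (3) says that $T_{\ol{\Theta J}B}$ is invertible for some $J$. Now use Theorem \ref{thmT} and Lemma \ref{lemH}.
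\end{proof}

\section{The main result}\label{S4}

Let $\vp$ be a unimodular function on $\T$ satisfying \eqref{LB}. In the four lemmas below we assume $p\ne2$. \emph{All constants depend only on $p$ and $M$.} Put
\[
 \tau=1-\frac2p,\qquad t=|\tau|\in(0,1),\qquad
 \rho=\Big(1-\frac1{8M^2}\Big)^{1/2},\qquad\alpha=\arcsin\rho<\frac\pi2 .
\]
Fix $\kappa$ with $1<\kappa<\min(\pi/(2\alpha),1/t)$, and define $s$ by
\begin{equation}\label{s}
 \frac ts+\frac1\kappa=1+t .
\end{equation}
Then $t<s<1$. Let $\mathcal M_sV=(\mathcal M(V^s))^{1/s}$, where $\mathcal M$ is the Hardy-Littlewood maximal operator. Since $\mathcal M$ is bounded on $L^{1/s}$, there is $D\ge2$ such that $\|\mathcal M_sV\|_1\le\frac D2\|V\|_1$ for all $V\ge0$. We work with the class
\[
 \mathcal V=\{V:\ V\ge1,\ \ \|V\|_1\le8,\ \ \mathcal M_sV\le DV\text{ a.e.}\}.
\]
For $V\in\mathcal V$ and every arc $Q$ we have
\begin{equation}\label{A1}
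 \gamma_Q(V)\le\av{V^s}_Q^{1/s}\le D\operatorname*{ess\,inf}_QV .
\end{equation}
In particular $A_Q(V^s)\le D^s$ and $\|\log V\|_*\le2\log D$.

\begin{lemma}\label{lemconv}
For every positive measurable $u$, the set $\mathcal B(u)=\{V^\tau:V\in\mathcal V,\ V\ge u\}$ is convex and weakly compact in $L^{1/t}$.
\end{lemma}

\begin{proof}
If $\tau>0$, a positive function $b$ belongs to $\mathcal B(u)$ exactly when
\[
 b\ge\max(1,u)^\tau,\qquad\av{b^{1/\tau}}_\T^{\tau}\le8^\tau,\qquad
 \av{b^{s/\tau}}_Q^{\tau/s}\le D^\tau b\ \text{ a.e.\ on each arc }Q .
\]
These conditions are convex, since power means of exponent at least $1$ are convex. If $\tau<0$, all three inequalities are reversed. They are again convex, since power means of negative exponent are concave.

The set is bounded in $L^{1/t}$; for $\tau<0$ this is because $b\le1$. It is norm closed, as one sees by passing to an almost everywhere convergent subsequence and applying Fatou's lemma to $V$ and $V^s$. Since $L^{1/t}$ is reflexive, it is weakly compact.
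\end{proof}

\begin{definition}
A pair $(b,H)$ is \emph{admissible} if $b=V^\tau$ with $V\in\mathcal V$, if $H\in H^1$, and if
\[
 |\vp b-H|\le\rho b\quad\text{a.e.\ on }\T .
\]
\end{definition}

By Lemma \ref{lemconv}, the admissible pairs with $V\ge u$ form a convex set. We first show that there are many of them.

\begin{lemma}\label{lemex}
If $u\ge1$ and $\|u\|_1\le2$, there is an admissible pair with $V\ge u$.
\end{lemma}

\begin{proof}
Take finitely many trigonometric polynomials $f_j\in H^p$ and $g_j\in H^p_-$, and put
\[
 X=\Big(\sum_j|f_j|^2\Big)^{1/2},\qquad Y=\Big(\sum_j|\vp f_j+g_j|^2\Big)^{1/2}.
\]
Apply the $p$-th power of \eqref{LB} to $\sum\zeta_jf_j$ and $\sum\zeta_jg_j$, where the $\zeta_j$ are independent standard complex Gaussian variables, and take expectations. This gives $\|X\|_p\le M\|Y\|_p$. We claim that some $b\in\mathcal B(u)$ satisfies
\begin{equation}\label{XY}
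 \int(8M^2Y^2-X^2)\,b\ge0 .
\end{equation}

Suppose first that $X\ne0$. Define, in the manner of Rubio de Francia,
\[
 V_0=u+\Big(\frac X{\|X\|_p}\Big)^p+\Big(\frac Y{\|Y\|_p}\Big)^p,\qquad
 V_{k+1}=V_0+D^{-1}\mathcal M_sV_k .
\]
The sequence increases, and $\|V_k\|_1\le2\|V_0\|_1\le8$. Its limit satisfies $V=V_0+D^{-1}\mathcal M_sV$, so $b=V^\tau\in\mathcal B(u)$. Note that $p\tau=p-2$. If $\tau>0$, H\"older's inequality and $V\ge(Y/\|Y\|_p)^p$ give
\[
 \int X^2b\le8^t\|X\|_p^2,\qquad\|Y\|_p^2\le\int Y^2b .
\]
If $\tau<0$, the bound $V\ge(X/\|X\|_p)^p$ and H\"older's inequality give
\[
 \int X^2b\le\|X\|_p^2,\qquad\|Y\|_p^2\le8^t\int Y^2b .
\]
In both cases \eqref{XY} follows. In particular $\mathcal B(u)$ is nonempty, which settles the case $X=0$.

The functions $\Xi=8M^2Y^2-X^2$ are bounded and form a convex cone. Let $\Xi_1,\dots,\Xi_n$ belong to it. The compact convex set $\{(\int\Xi_ib)_i:b\in\mathcal B(u)\}$ meets $[0,\infty)^n$. Otherwise, separation would give numbers $c_i\ge0$ with $\int(\sum c_i\Xi_i)b<0$ for all $b\in\mathcal B(u)$, contrary to \eqref{XY}. By weak compactness, a single $b\in\mathcal B(u)$ therefore satisfies \eqref{XY} for all choices of polynomials. In particular,
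\[
 \int|f|^2b\le8M^2\int|\vp f+g|^2b
\]
for all trigonometric polynomials $f\in H^p$ and $g\in H^p_-$.

Let $O\in H^2$ be outer with $|O|^2=b$, and put $\psi=\vp\,\ol O/O$. Then $|\vp f+g|^2b=|\psi fO+g\ol O|^2$. The functions $fO$ are dense in $H^2$, and the functions $g\ol O$ are dense in $H^2_-$. Hence $\|F\|_2^2\le8M^2\|P_+(\psi F)\|_2^2$ for $F\in H^2$. As $|\psi|=1$, this means that $\|P_-(\psi F)\|_2\le\rho\|F\|_2$. Nehari's theorem provides $k\in H^\infty$ with $|\psi-k|\le\rho$. Since $\psi O^2=\vp b$, the pair $(b,kO^2)$ is admissible.
\end{proof}

Each admissible pair determines a factorization of $\vp$. The function $\ol\vp H/b$ takes its values in the disk $|\zeta-1|\le\rho$, so its principal logarithm $v_1+iv_2$ satisfies
\[
 |v_1|\le-\log(1-\rho),\qquad|v_2|\le\alpha .
\]
Let $h$ be the outer function with $h(0)>0$ and
\begin{equation}\label{h}
 |h|^2b=\exp(-v_1-\tilde v_2).
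\end{equation}
To treat both ranges of $p$ together, set
\[
 (w,\sigma)=(|h|^p,|h|^{-p'})\ \text{ if }p>2,\qquad
 (w,\sigma)=(|h|^{-p'},|h|^p)\ \text{ if }p<2 .
\]
By \eqref{Ap}, our aim is to bound $A_Q(w)$ and $A_Q(\sigma)$. The second bound holds for every admissible pair.

\begin{lemma}\label{lemh}
There is a constant $C_0$ such that every admissible pair has the following properties.
\begin{itemize}
\item[(i)] The function $\vp h/\ol h$ is inner.
\item[(ii)] The norms $\|\log|h|\|_*$, $\|\log|h|\|_2$ and $\|1/h\|_{2/(1+t)}$ are at most $C_0$.
\item[(iii)] $A_Q(w^{1-t}V^t)\le C_0$ and $A_Q(\sigma)\le C_0$ for all arcs $Q$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $H=J_HO_H$ with $J_H$ inner and $O_H$ outer. Then $|O_H|=be^{v_1}$, so the outer functions $h^2O_H$ and $\exp(-\tilde v_2+iv_2)$ have the same modulus. They differ by a unimodular constant $c$, whence $(h/\ol h)\,O_H/|O_H|=ce^{iv_2}$. On the other hand $H/|H|=\vp e^{iv_2}$. Thus $\vp h/\ol h=cJ_H$, which is (i).

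The first two bounds in (ii) follow from \eqref{h}, from \eqref{A1} and from $0\le\log V\le2V^{1/2}$. For the third, write $|h|^{-2}=b\,e^{v_1+\tilde v_2}$. Here $b$ is bounded in $L^{1/t}$, and $e^{\tilde v_2}$ is bounded in $L^1$ by \eqref{HS}, so H\"older's inequality applies.

For (iii), let $\Omega=(|h|^2b)^{\sign\tau}$. Since $\kappa\alpha<\pi/2$, \eqref{HS} and \eqref{h} show that $A_Q(\Omega^{\pm\kappa})$ and $A_Q(\Omega)$ are uniformly bounded. We have $(2/p,2/p')=(1-t,1+t)$ if $p>2$, and $(2/p',2/p)=(1-t,1+t)$ if $p<2$. In both cases
\[
 \Omega=w^{1-t}V^t=\sigma^{-(1+t)}V^t .
\]
The first equality gives the first bound. By \eqref{s}, the second can be written as $\sigma=(V^s)^\theta(\Omega^{-\kappa})^{1-\theta}$ with $\theta=t/(s(1+t))\in(0,1)$. Hence $A_Q(\sigma)\le A_Q(V^s)^\theta A_Q(\Omega^{-\kappa})^{1-\theta}$, which is bounded.
\end{proof}

It remains to choose the pair so as to control $w$. Let $\mathcal D_N$ be the set of dyadic arcs of generation at most $N$. We call the arcs of generation $N$ atoms, and write $E_N$ for the operator of averaging over them. For an admissible pair put
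\[
 w_N=\exp(E_N\log w),\qquad R_Q=A_Q(w_N)=\frac{\av{w_N}_Q}{\gamma_Q(w)}\quad(Q\in\mathcal D_N).
\]
The next lemma is the central step.

\begin{lemma}\label{lemfix}
There is a constant $L$ with the following property. For every $N$ there is an admissible pair such that $R_Q\le L$ for all $Q\in\mathcal D_N$.
\end{lemma}

\begin{proof}
For every admissible pair, $R_Q=1$ on atoms. Moreover, as $\log w$ has bounded BMO norm, there is a constant $C_1$ such that
\begin{equation}\label{child}
 R_Q\le C_1\max(R_{Q'},R_{Q''})
\end{equation}
whenever $Q',Q''\in\mathcal D_N$ are the two halves of $Q$. Let $L\ge1$ be a number to be fixed later. Let $\chi:[0,\infty)\to[0,1]$ be continuous, equal to $1$ on $[0,L]$ and to $0$ on $[2L,\infty)$. To an admissible pair we associate the function
\[
 \Phi=w_N\max_{Q\in\mathcal D_N}\chi(R_Q)\,\gamma_Q(V/w)\,\mathbf 1_Q ,
\]
which is constant on atoms.

\emph{Step 1: $\|\Phi\|_1\le C_2L$, with $C_2$ independent of $N$, of $L$ and of the pair.}
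Let $\ell=\log(V/w)$, and let $C_3>0$ be a uniform bound for $\|\ell\|_*$. Put $\mathcal A=\{Q\in\mathcal D_N:R_Q\le2L\}$. We select a family $\mathcal S\subset\mathcal A$ by a stopping time. It contains the maximal arcs of $\mathcal A$. With each arc $P$ it contains the successors of $P$, defined as the maximal arcs $P'\in\mathcal A$ such that $P'\subset P$ and
\[
 \av\ell_{P'}>\av\ell_P+2C_3 .
\]
Since $\int_P|\ell-\av\ell_P|\le C_3|P|$, the successors cover at most half of $P$. Let $P^\circ$ be the rest of $P$. The sets $P^\circ$, $P\in\mathcal S$, are disjoint, so \eqref{A1} gives
\[
 \sum_{P\in\mathcal S}|P|\,\gamma_P(V)\le2D\sum_{P\in\mathcal S}\int_{P^\circ}V\le16D .
\]
If $Q\in\mathcal A$ and $P$ is the smallest arc of $\mathcal S$ containing $Q$, then $\gamma_Q(V/w)\le e^{2C_3}\gamma_P(V/w)$. Consequently
\[
 \|\Phi\|_1\le e^{2C_3}\sum_{P\in\mathcal S}\gamma_P(V/w)\int_Pw_N
 =e^{2C_3}\sum_{P\in\mathcal S}R_P\,|P|\,\gamma_P(V)\le32De^{2C_3}L .
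\]

\emph{Step 2: some admissible pair satisfies $V\ge\Phi/(2C_2L)$.}
Let $\mathcal U$ be the set of functions $u\ge1$ that are constant on atoms and satisfy $\|u\|_1\le2$. It is a compact convex subset of a finite dimensional space. Cover it by finitely many relatively open sets $\{u\in\mathcal U:u<2u_j\}$ with $u_j\in\mathcal U$, and let $(\theta_j)$ be a continuous partition of unity subordinate to this cover. By Lemma \ref{lemex}, there are admissible pairs $(b_j,H_j)$ with $b_j\in\mathcal B(u_j)$. Put
\[
 (b(u),H(u))=\sum_j\theta_j(u)\,(b_j,H_j).
\]
If $\theta_j(u)>0$, then $b_j\in\mathcal B(u/2)$. By convexity, the pair $(b(u),H(u))$ is admissible and its weight satisfies $V(u)\ge u/2$.

At almost every point of $\T$, the functions $\log b(u)$, $v_1(u)$ and $v_2(u)$ depend continuously on $u$. The first is dominated by $\max_j|\log b_j|\in L^2$, and the other two are uniformly bounded. So all three are continuous maps from $\mathcal U$ to $L^2$, and the same is true of $\tilde v_2(u)$. By \eqref{h}, $E_N\log w$ and $E_N\log V$ are continuous in $u$, and hence so is $\Phi$.

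By Step 1, the map $u\mapsto1+\Phi(u)/(C_2L)$ sends $\mathcal U$ into itself. Brouwer's theorem gives a fixed point $u$, and there $V\ge u/2\ge\Phi/(2C_2L)$.

\emph{Step 3: for this pair, $R_Q\le L$ implies $R_Q\le C_0(2C_2L)^t$.}
Let $Q\in\mathcal D_N$ and $R_Q\le L$. On $Q$ we have
\[
 V\ge(2C_2L)^{-1}\gamma_Q(V/w)\,w_N .
\]
The right hand side is constant on atoms, so it is also a lower bound for $\exp(E_N\log V)$. With $\Omega=w^{1-t}V^t$, Jensen's inequality gives, on $Q$,
\[
 E_N\Omega\ge w_N^{1-t}\exp(tE_N\log V)\ge(2C_2L)^{-t}\gamma_Q(V/w)^t\,w_N .
\]
Average over $Q$, using $\av{w_N}_Q=R_Q\gamma_Q(w)$. The result is
\[
 \av\Omega_Q\ge(2C_2L)^{-t}R_Q\,\gamma_Q(\Omega).
\]
Since $A_Q(\Omega)\le C_0$ by Lemma \ref{lemh}, the claim follows.

Because $t<1$, we can now fix $L\ge1$, independent of $N$, such that $C_1C_0(2C_2L)^t\le L$. We argue upwards from the atoms, where $R_Q=1$. If $R_{Q'},R_{Q''}\le L$ for the two halves of $Q$, Step 3 improves both bounds to $L/C_1$. Then \eqref{child} gives $R_Q\le L$.
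\end{proof}

We can now state the factorization theorem in quantitative form.

\begin{theorem}\label{thmmain}
Let $1<p<\infty$, and let $\vp$ be a unimodular function on $\T$ satisfying \eqref{LB}. Then $\vp=J\ol h/h$, where $J$ is inner, $h$ is outer, and $|h|^p$ is an $(A_p)$ weight whose constant is bounded in terms of $p$ and $M$ only.
\end{theorem}

We draw the consequences first and complete the proof afterwards.

\begin{proof}[Proof of Theorem \ref{thmT}]
In view of Section \ref{S2} and Theorem \ref{thmmain}, only (1)$\Rightarrow$(3) for general $\vp$ remains. By (1), $\|f\|_p\lesssim\|\vp f\|_p$ on $H^p$. Testing on outer functions of modulus $1$ on a given set and of small modulus elsewhere shows that $1/\vp\in L^\infty$. Let $O$ be outer with $|O|=|\vp|$. Then $T_O$ is invertible and $T_\vp=T_{\vp/O}T_O$, so $T_{\vp/O}$ is bounded below. Theorem \ref{thmmain} gives $\vp/O=J\ol h/h$. For $\vp_0=O\ol h/h$, the operator $T_{\vp_0}=T_{\ol h/h}T_O$ is invertible.
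\end{proof}

\begin{corollary}
Let $1<p<\infty$. A nonzero Toeplitz operator on $H^p$ has closed range if and only if it is left or right invertible. In particular, the kernel and the range of such an operator are complemented in $H^p$.
\end{corollary}

\begin{proof}
By Coburn's lemma (see \cite{BS}), either $T_\vp$ on $H^p$ or $T_{\ol\vp}$ on $H^{p'}$ is injective. If the range is closed, that operator is bounded below, and hence left invertible by Theorem \ref{thmT}. The converse is clear.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmK}]
An interpolating sequence for $K^p_I$ is interpolating for $H^p$, so we may assume $S\in(C)$ throughout. Let $B$ be its Blaschke product, and use Lemma \ref{lemR} with $B_1=B$ and $B_2=1$.

The sequence is interpolating if and only if $T_{I\ol B}$ is bounded below on $H^{p'}$. By Theorem \ref{thmT}, this means that $I\ol B=JW/\ol W$ with $J$ inner, $W$ outer and $|W|^p\in(A_p)$. In that case $T_{\ol IB}$ is right invertible, which gives the linear interpolation operator. Moreover $G=BJW=I\ol W$ belongs to $H^p\cap I\ol{H^p}=K^p_{zI}$ and vanishes on $S$. Conversely, given $G$ with outer factor $W$, write $G=BJ_1W$ and $I\ol G=J_2W$ with $J_1,J_2$ inner. Then $I\ol B=J_1J_2W/\ol W$. This proves (1).

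The sequence is sampling for $K^p_I$ if and only if $T_{\ol IB}$ is bounded below on $H^p$. It is complete interpolating for $K^p_{IJ}$ if and only if $T_{\ol{IJ}B}$ is invertible. So (2) is the equivalence of (1) and (3) in Theorem \ref{thmT}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}]
If $p=2$, Nehari's theorem gives $H\in H^\infty$ with $|\vp-H|\le\rho$. Define $h$ by \eqref{h} with $b=1$. Then $\vp h/\ol h$ is inner, as in Lemma \ref{lemh}(i), and $|h|^2\in(A_2)$ by \eqref{HS}.

Let $p\ne2$. For each $N$ take the pair given by Lemma \ref{lemfix}, with associated functions $h^{(N)}$, $w^{(N)}$ and $\sigma^{(N)}$. By Lemma \ref{lemh}(ii), the functions $\log h^{(N)}$ are bounded in $H^2$. Along a subsequence they converge weakly to a function $\log h\in H^2$. Then $h$ is outer, $h^{(N)}\to h$ locally uniformly in $\DD$, and $\|\log|h|\|_*\le C_0$.

We first show that the factorization survives in the limit. Put $r=2/(1+t)>1$. The outer functions $1/h^{(N)}$ are bounded in $H^r$ and converge locally uniformly to $1/h$, so they converge weakly in $L^r(\T)$. By Lemma \ref{lemh}(i), $\vp/\ol{h^{(N)}}$ is an inner multiple of $1/h^{(N)}$, and thus belongs to $H^r$. Its weak limit $\vp/\ol h$ therefore belongs to $H^r$ as well. This limit has the same modulus as the outer function $1/h$. Hence $\vp/\ol h=J/h$ with $J$ inner.

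Next define $w$ and $\sigma$ from $h$ as before, and let $Q\in\mathcal D_n$. For $N\ge n$, Jensen's inequality and Lemma \ref{lemfix} give
\[
 \av{\exp(E_n\log w^{(N)})}_Q\le\av{\exp(E_N\log w^{(N)})}_Q\le L\,\gamma_Q(w^{(N)}).
\]
The two outer terms depend continuously on finitely many averages of $\log w^{(N)}$, and these averages converge. So $\av{\exp(E_n\log w)}_Q\le L\gamma_Q(w)$. Letting $n\to\infty$ and using Fatou's lemma, we obtain $A_Q(w)\le L$. The same argument, starting from Lemma \ref{lemh}(iii), gives $A_Q(\sigma)\le C_0$.

Finally, an arbitrary arc $Q$ is covered by at most two dyadic arcs that meet it and have length between $|Q|$ and $2|Q|$. Since $\|\log|h|\|_*\le C_0$, the geometric means of $|h|$ over these arcs are comparable to $\gamma_Q(|h|)$. Thus $A_Q(w)$ and $A_Q(\sigma)$ are bounded over all arcs by a constant depending only on $p$ and $M$. By \eqref{Ap}, $|h|^p\in(A_p)$.
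\end{proof}

\end{document}
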